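\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\indic}{\mathbb{I}}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\Gr}{Gr}

\title{Mean-field asymptotics of the percolation threshold\\ on graphs of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study bond percolation on a transitive graph of degree $d$ and superlinear growth. It is known that $1/d<p_c\le C/d$, and that $dp_c$ need not tend to $1$ as $d\to\infty$. We determine exactly when it does. Let $\kappa d$ be the least size of the edge boundary of a finite set with at least $d/2$ vertices. The main result is that $dp_c-1$ lies between two negative powers of $\kappa$, up to universal constants, so that $p_c\sim1/d$ if and only if $\kappa\to\infty$. In particular, spread-out percolation has the mean-field threshold on every transitive graph of superlinear growth, which was known under polynomial growth. The upper bound holds for all regular graphs with a polynomial isoperimetric inequality, and on finite graphs it gives a giant component of the Erd\H{o}s--R\'enyi density. As in the work of Mountford, Vares and Xue on layered percolation, we compare a cluster with a branching envelope until attrition sets in, and then count its exits. The percolative regime is treated by a renormalization that needs no geometric blocks.
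\end{abstract}

\section{Introduction}\label{intro}

Let $G=(V,E)$ be a locally finite simple graph, and let each edge be open with probability $p$, independently. We write $p_c=p_c(G)$ for the threshold at which an infinite open cluster appears, and $\partial A$ for the set of edges with exactly one endpoint in $A$. By a transitive graph we mean an infinite, connected, vertex-transitive one. If $\Gr(r)$ is the number of vertices in a ball of radius $r$, the graph has superlinear growth when $\Gr(r)/r$ is unbounded. Otherwise $p_c=1$. In a graph of degree $d$ the cluster of a vertex is dominated by a branching process, so $p_c\ge1/(d-1)$. Our purpose is to decide for which transitive graphs of large degree this bound is asymptotically exact, that is,
\begin{equation}\label{mf}
p_c=\frac{1+o(1)}{d}.
\end{equation}

This has been proved one family at a time: by Kesten \cite{kesten} and Hara and Slade \cite{HS} for $\Z^k$ as $k\to\infty$, by Penrose \cite{penrose} for spread-out models on $\Z^k$ with $k\ge2$ fixed, and by Spanos and Tointon \cite{ST} for spread-out models on transitive graphs of superlinear polynomial growth. On the other hand, Easo and Hutchcroft \cite[Figure 5]{EH} observed that \eqref{mf} fails for large cliques laid out on a square grid. They conjectured that $p_c\le C/d$ nevertheless holds, with a universal $C$, for all transitive graphs of superlinear growth. Hartarsky, Severo and Teixeira \cite{HST} recently proved that conjecture, by showing that a weighted isoperimetric inequality with a large constant implies percolation. Applied to a single vertex, such an inequality requires a large expected degree, so it does not decide when \eqref{mf} holds.

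Our first step, a comparison with a branching envelope, is as in the work of Mountford, Vares and Xue \cite{MVX}, which builds on that of Lalley \cite{lalley}. They treat critical one-dimensional layers of range $N$, joined by weak vertical edges. A horizontal cluster follows a branching envelope until \emph{attrition}, the loss of offspring to sites already visited, stops it. Percolation is then decided by the expected number $\kappa$ of open edges through which the cluster leaves its layer. For small $\kappa$ the clusters form a subcritical branching process, and for large $\kappa$ they can start a renormalization.

On a general graph there are no layers, but this description still makes sense. Attrition is negligible while the cluster has $o(d)$ vertices. When $p$ is near $1/d$, the expected number of open exits from the worst set on which attrition can act is about
\begin{equation}\label{kappa}
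\kappa=\kappa(G)=\frac1d\min\bigl\{|\partial A|:\ d/2\le|A|<\infty\bigr\}.
\end{equation}
Our main result is that this number alone decides whether \eqref{mf} holds.

\begin{theorem}\label{thm:main}
There are universal constants $c,C>0$ such that every transitive graph of degree $d$ and superlinear growth satisfies
\[
c\,\kappa^{-3/2}\ \le\ d\,p_c-1\ \le\ C\kappa^{-c}.
\]
In particular, a sequence of such graphs satisfies \eqref{mf} if and only if $\kappa\to\infty$.
\end{theorem}

The condition is easy to check, because $\kappa<d/16$ forces an invariant partition of the graph into finite pieces with few edges between them (Lemma \ref{lem:block}).

\begin{corollary}\label{cor:main}
Let $G$ be transitive, of degree $d$ and superlinear growth.
\begin{enumerate}
\item[(i)] Let $G_r$ be obtained by joining all distinct vertices at distance at most $r$, and let $d_r$ be its degree. Then $1\le d_r\,p_c(G_r)\le1+C\Gr(r-1)^{-c}$.
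\item[(ii)] If $G$ is also edge-transitive, then $1\le dp_c\le1+Cd^{-c}$.
\item[(iii)] Let $\Gamma$ be a finitely generated group that is not virtually cyclic. Its Cayley graphs satisfy \eqref{mf} as their degree tends to infinity if and only if the finite subgroups of $\Gamma$ have bounded order.
\end{enumerate}
\end{corollary}

For the upper bound, transitivity serves only to provide an isoperimetric inequality. Given $a\in(0,1]$ and $K\ge1$, consider the condition
\begin{equation}\label{iso}
|\partial A|\ge Kd\,\bigl(2|A|/d\bigr)^{a}\quad\text{for all finite $A$ with } d/2\le|A|\le|V|/2 .
\end{equation}
Let $\zeta(\lambda)$ be the survival probability of a Poisson$(\lambda)$ branching process.

\begin{theorem}\label{thm:iso}
For each $a\in(0,1]$ there is $K_0$ such that every infinite graph with degrees in $[d,2d]$ that satisfies \eqref{iso} with $K\ge K_0$ has $dp_c\le1+K^{-a/150}$.
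\end{theorem}

\begin{theorem}\label{thm:giant}
Fix $a\in(0,1]$ and $\lambda>1$. Consider a sequence of regular graphs that satisfy \eqref{iso} with $d$ equal to the degree and $K\to\infty$, and let $p=\lambda/d$. If the graphs are infinite, the probability that a vertex lies in an infinite cluster tends to $\zeta(\lambda)$, uniformly in the vertex. If they are finite, then with probability tending to one the largest cluster has $(\zeta(\lambda)+o(1))|V|$ vertices and every other cluster has $o(|V|)$ vertices.
\end{theorem}

For finite graphs, the case $a=1$ corresponds to the theorem of Diskin, Erde, Kang and Krivelevich \cite{DEKK} on graphs with a large Cheeger constant. The case $a<1$ includes the hypercube, treated by Ajtai, Koml\'os and Szemer\'edi \cite{AKS}, and allows the Cheeger constant to decay like a power of $|V|/d$.

\begin{remark}
(a) The role of $\kappa$ can be guessed from the Cartesian product of $\Z^k$ with a very large clique, where $\kappa$ is about $2k$. At $p=(1+\epsilon)/d$ each clique contains a giant cluster of density about $2\epsilon$. This giant has of order $\epsilon^2\kappa$ open edges to other giants, so one expects $dp_c-1$ to be of order $\kappa^{-1/2}$. We prove a lower bound of this order whenever $\kappa\le cd^{2/3}$. We do not determine the optimal exponent in the upper bound.

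(b) The critical inverse temperature of the Ising model on $G$ satisfies $1/(d-1)\le\tanh\beta_c\le p_c$, by Fisher's bound \cite{fisher} and the usual comparison of the FK measure with a product measure. Hence $d\beta_c\to1$ along any sequence in Theorem \ref{thm:main} with $\kappa\to\infty$.

(c) Section \ref{sec:envelope} treats the scales at which the envelope is accurate. Section \ref{sec:true} proves the estimate that takes the true cluster from one larger scale to the next. Small $\kappa$ is handled in Subsection \ref{sec:sub} and large $\kappa$ in Subsection \ref{sec:sup}, and the remaining statements are deduced in Subsections \ref{sec:trans} and \ref{sec:finite}. Two deterministic lemmas are proved in the appendix.
\end{remark}

\section{The envelope process}\label{sec:envelope}

From now on all degrees lie in $[d,2d]$. We put $\|F\|=|F|/d$ for a set $F$ of edges, and $\|f\|=d^{-1}\sum_ef(e)$ for $f:E\to[0,\infty)$. Since $G$ is simple,
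\begin{equation}\label{small}
\|\partial A\|\ge|A|(d+1-|A|)/d\ge\max\{1,|A|/2\}\qquad\text{if }1\le|A|\le d/2 .
\end{equation}
Give each edge an independent exponential clock of rate $1/d$, and open the edge when its clock rings. The configuration at time $t$ has the law $\P_t$ of percolation with parameter $p=1-e^{-t/d}\le t/d$. We write $\cC_A$, or $\cC_A(t)$, for the union of the clusters that meet $A$. For $x\notin W$, we write $\cC_x^W$ for the cluster of $x$ after the vertices of $W$ have been deleted.

\begin{lemma}\label{lem:env}
Let $1/d\le\epsilon\le1/10$. For every finite set $A$,
\[
\P_{1+4\epsilon}\bigl(|\cC_A|<\epsilon d\bigr)\le e^{-\epsilon|A|}.
\]
\end{lemma}

\begin{proof}
Declare the vertices of $A$ discovered and active. At each step, deactivate an active vertex and test its edges to undiscovered vertices. The endpoints of the open ones become discovered and active. Stop when no vertex is active or at least $\epsilon d$ have been discovered. Before that time, the number $X$ of new vertices in a step is conditionally binomial with at least $(1-\epsilon)d$ trials. Since $dp\ge(1+4\epsilon)(1-\epsilon)$, the conditional mean of $e^{-\epsilon(X-1)}$ is at most
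\[
\exp\bigl\{\epsilon-(1+4\epsilon)(1-\epsilon)^2\epsilon(1-\epsilon/2)\bigr\}\le1 .
\]
So if $Y$ is the number of active vertices, $e^{-\epsilon Y}$ is a supermartingale. It starts at $e^{-\epsilon|A|}$, and it ends at $1$ when $|\cC_A|<\epsilon d$.
\end{proof}

In a $d$-regular graph, each step has between $d-k$ and $d$ trials until $k$ vertices are found. Let $\zeta_k(\lambda)$ be the probability that a Poisson$(\lambda)$ branching process has at least $k$ individuals in total. Then, uniformly in the $d$-regular graph and in $x$,
\begin{equation}\label{local}
\P_t(|\cC_x|\ge k)\to\zeta_k(\lambda)\qquad\text{as }d\to\infty\text{ and }t\to\lambda .
\end{equation}
Moreover $\zeta_k(\lambda)\downarrow\zeta(\lambda)$ as $k\to\infty$.

\section{The true process beyond the attrition scale}\label{sec:true}

In this section $G$ is infinite and satisfies \eqref{iso}. Together with \eqref{small} this gives, for finite nonempty $A$,
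\begin{equation}\label{sizes}
\|\partial A\|\ge1\qquad\text{and}\qquad|A|\le d\,\|\partial A\|^{1/a}.
\end{equation}
Define
\[
\cut(S)=\min\{\|\partial A\|:\ S\subset A,\ |A|<\infty\},
\]
with $\cut(S)=\infty$ for infinite $S$. For finite $W$ and $n>0$, let
\[
\Psi_t(W,n)=\frac1d\sum_{zy\in\partial W}\E_t\Bigl[1-e^{-|\cC_y^W|/n}\Bigr].
\]
In sums over $\partial W$, the endpoint outside $W$ is always called $y$. The quantity $\Psi_t$ is nondecreasing in $t$. It measures the rate at which a cluster equal to $W$ grows, in units of $n$ vertices. Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST} bound the number of edges of $\partial W$ that lead to infinity in terms of a minimal cut, assuming $p>p_c$. The following is a finite-scale counterpart, which we prove by a different method. Throughout, $q=70/a$.

\begin{proposition}\label{prop:step}
Let $b$ be an integer, large enough in terms of $a$, and put $m=b^{12}$. Let $0<n\le d\,b^{2q/a}$ and $[t,t+1/b]\subset[1,2]$. Suppose that for all $x\in V$ and $s\in[t,t+1/b]$,
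\begin{equation}\label{hyp}
\P_s\bigl(\cut(\cC_x)\ge m\bigr)\ge1/b,\qquad
\P_s\bigl(\cut(\cC_x)\ge m,\ |\cC_x|<n\bigr)\le e^{-b}.
\end{equation}
Then $\Psi_{t+1/b}(W,n)\ge b^{q}$ for every finite $W$ with $\cut(W)\ge b^{2q}$.
\end{proposition}

To prove it we consider the probability $u(x)$ that $\cC_x^W$ is large, given that it does not die out early. We show that if $\Psi$ is small, then $u$ varies slowly along edges. A level set of $u$ then gives a small cut around $W$. Since $d$ may be arbitrarily large compared with $b$, no estimate may lose a factor depending on $d$. The next two lemmas, proved in the appendix, take care of this.

\begin{lemma}\label{lem:cells}
For $m\ge2$ there is a partition of $V$ into finite sets, called cells, such that $\|\partial Q\|\le m$ for each cell $Q$, and each set $S$ with $\cut(S)\le m$ meets at most $3m$ cells.
\end{lemma}

We fix such a partition and write $Q_x$ for the cell containing $x$.

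\begin{lemma}\label{lem:level}
Let $W$ be finite, let $v:V\to[0,1]$ vanish on $W$, and suppose that $U=\{x\notin W:v(x)<1\}$ is finite. Let $\ell\ge0$ be a function on edges, $g\ge0$ a function on cells, and $\eta>0$ a number with $\eta(1+|U|/d)\le1/80$. Suppose that $v(y)\le\ell(zy)$ for $zy\in\partial W$, and that
\[
|v(x)-v(y)|\le\ell(xy)+g(Q_x)+g(Q_y)+\eta
\]
for all edges $xy$ with $x,y\notin W$. Then
\[
\cut(W)\le16\|\ell\|+336\,m^{1+1/a}\sum_Qg(Q).
\]
\end{lemma}

\subsection{Comparison of two conditional probabilities}

An \emph{exploration} queries a bounded number of distinct edges, choosing each as a function of the previous answers. It \emph{decides} an event if the answers determine whether the event occurs.

\begin{lemma}\label{lem:compare}
Let $\P$ be percolation with parameter $p$. For $i=1,2$, let $R_i\subset B_i$ be events with $\P(B_i)\ge\theta>0$, and let $B_i$ be decided by an exploration that queries $e$ with probability $\delta_i(e)$. Assume that $R_2$ is increasing. Let $D$ be an event with $\P(B_1\setminus(R_1\cup D))\le\eta$, and put $I(e)=\P(\omega\in D,\ \omega\cup\{e\}\notin D)$. Then, for each integer $J\ge1$,
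\begin{multline*}
\P(R_2\mid B_2)-\P(R_1\mid B_1)\\
\le(1-\theta)^J+\frac J\theta\Bigl(\eta+\P(R_2\cap D)+Jp\sum_e(\delta_1(e)+\delta_2(e))I(e)\Bigr).
\end{multline*}
\end{lemma}

The proof resamples one queried edge at a time, as in \cite{OSSS} and in Gladkov's Harris inequality for decision trees \cite{gladkov}. It repeats this until success, as in partial rejection sampling \cite{GJL}.

\begin{proof}
Sample $\omega_0$ from $\P$, and let a current configuration $\xi$ start at $\omega_0$. Run the exploration for $B_2$ on $\xi$ once, and then run the exploration for $B_1$ repeatedly. Each time an edge is queried, read its state in $\xi$ and replace that state by a fresh Bernoulli$(p)$ variable. Let $\omega_j$ be the value of $\xi$ after $j$ runs. The edges queried in one run are distinct, so run $j+1$ is an exploration of $\omega_j$.

The \emph{history} consists of the queries made and the states read. By induction on the number of queries, the following holds given the history: $\xi$ has law $\P$, the configuration $\omega_0$ is known on the edges queried so far, and $\omega_0=\xi$ on all other edges.

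Let $\sigma=\min\{j\ge1:\omega_j\in B_1\}$. It follows that, given $\omega_0\in B_2$, the variable $\sigma$ is geometric with parameter $\P(B_1)$ and $\omega_\sigma$ has law $\P(\cdot\mid B_1)$. Hence
\begin{align}
\P(R_2\mid B_2)-\P(R_1\mid B_1)&\le\P(\omega_0\in R_2,\ \omega_\sigma\notin R_1\mid\omega_0\in B_2)\notag\\
&\le(1-\theta)^J+\frac1\theta\sum_{j=1}^J\bigl(\eta+\P(\omega_0\in R_2,\ \omega_j\in D)\bigr).\label{geom}
\end{align}

Now condition on the history, let $e$ be the next query, and consider its effect on the mean of $\indic_{R_2}(\omega_0)\indic_D(\xi)$. If $e$ was queried before, the conditional law of the pair $(\omega_0,\xi)$ does not change. Otherwise $\omega_0(e)$ and $\xi(e)$ pass from being equal to being independent. Writing $\nabla_ef(\omega)=f(\omega\cup\{e\})-f(\omega\setminus\{e\})$, the mean changes by
\[
-p(1-p)\,\E\bigl[\nabla_e\indic_{R_2}(\omega_0)\,\nabla_e\indic_D(\xi)\mid\text{history}\bigr]
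\le p(1-p)\,\P(\nabla_e\indic_D=-1)=pI(e).
\]
Here we used that $\nabla_e\indic_{R_2}\in\{0,1\}$ and that $\xi$ has conditional law $\P$. Summing over the queries of the first $j$ runs gives
\[
\P(\omega_0\in R_2,\ \omega_j\in D)\le\P(R_2\cap D)+p\sum_e\bigl(\delta_2(e)+(j-1)\delta_1(e)\bigr)I(e).
\]
Inserting this in \eqref{geom} proves the lemma.
\end{proof}

\subsection{A cheap exploration}

Fix a finite set $W$. For $x\notin W$, say that $x$ is \emph{attached} if an open edge joins $\cC^W_x$ to $W$, and let
\[
B_x=\{x\text{ is attached}\}\cup\{\cut(\cC_x^W)\ge m\}.
\]
The numbers $I(e)$ in Lemma \ref{lem:compare} are deterministic. We may therefore choose explorations that avoid the edges where they are large.

\begin{lemma}\label{lem:cheap}
Let $s\le2$ and let $\pi:E\to[0,\infty)$ have finite support. There are numbers $\gamma(Q)\ge0$ and, for each $x\notin W$, an exploration deciding $B_x$, whose query probabilities $\delta_x(e)$ under $\P_s$ satisfy
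\[
\|\delta_x\pi\|\le\gamma(Q_x),\qquad\sum_Q\gamma(Q)\le42\,m^3\|\pi\|.
\]
\end{lemma}

\begin{proof}
The \emph{price} of a cell is the sum of $\pi(e)/d$ over the edges with an endpoint in it. The prices add up to at most $2\|\pi\|$. To \emph{inspect} a cell is to query those of these edges that have not yet been queried.

At each stage, let $S$ be the set of vertices joined to $x$ outside $W$ by edges already found open. If $\cut(S)\ge m$, stop: $B_x$ occurs. If all cells meeting $S$ have been inspected, stop: then $S=\cC_x^W$, all edges touching $S$ are known, and $B_x$ is decided. Otherwise inspect the cheapest uninspected cell that meets $S$, breaking ties by a fixed order. By Lemma \ref{lem:cells}, at most $3m$ cells are inspected. Let $h_x$ be the largest price among them, and put
\[
\gamma(Q)=3m\,\E_s\max_{x\in Q\setminus W}h_x,
\]
where an empty maximum is $0$. This gives the first bound.

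Fix $h>0$. Call a cell \emph{dear} if its price exceeds $h$, and \emph{cheap} otherwise. Let $H$ be the subgraph induced by the vertices outside $W$ that lie in cheap cells. Suppose that $Q_x$ is cheap and $h_x>h$. Just before the first dear cell is inspected, $\cut(S)<m$ and every cheap cell meeting $S$ has been inspected. So the open cluster $S'$ of $x$ in $H$ is contained in $S$, and $S'$ meets at most $3m$ cells. There is also an open path from $x$ to a dear cell that avoids $W$. Hence $S'$ contains an endpoint of an open edge in the boundary of some dear cell.

Each such edge has at most one endpoint in $H$, so it accounts for at most $3m$ cells $Q_x$. A cell has at most $2m$ open boundary edges on average. Therefore
\[
\sum_Q\P_s\Bigl(\max_{x\in Q\setminus W}h_x>h\Bigr)\le(1+6m^2)\,\#\{\text{cells of price}>h\}.
\]
Integration over $h$ gives $\sum_Q\gamma(Q)\le3m\cdot7m^2\cdot2\|\pi\|$.
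\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}

Put $L=b^q$ and suppose that $\Psi_{t+1/b}(W,n)<L$. We show that $\cut(W)<b^{2q}$. Since $\min\{z,1\}\le2(1-e^{-z})$ for $z\ge0$, for all $s\le t+1/b$ we have
\begin{equation}\label{twosums}
\frac1d\sum_{zy\in\partial W}\P_s(|\cC_y^W|\ge n)\le2L,\qquad
\frac1d\sum_{zy\in\partial W}\E_s\bigl[|\cC_y^W|;\,|\cC_y^W|<n\bigr]\le2nL .
\end{equation}

Let $N$ be the number of open edges $zy\in\partial W$ with $|\cC_y^W|\ge n$. It is an increasing function of finitely many edges, and $\E_{t+1/b}N\le4L$ because $p\le2/d$. Let $\pi_s(e)=\P_s(N(\omega\cup\{e\})>N(\omega))$. Russo's formula gives
\[
\frac{\partial}{\partial s}\E_sN=\frac1d\sum_e\E_s\bigl[N(\omega\cup\{e\})-N(\omega)\bigr]\ge\|\pi_s\|.
\]
So we can fix $s\in[t,t+1/b]$ such that $\pi=\pi_s$ satisfies $\|\pi\|\le4bL$.

For $x\notin W$ define
\[
R_x=B_x\cap\{|\cC_x^W|\ge n\},\qquad D_x=\{x\text{ is attached},\ |\cC_x^W|<n\}.
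\]
The event $R_x$ is increasing. If $x$ is not attached, then $\cC_x^W=\cC_x$. Hence \eqref{hyp} yields
\begin{equation}\label{hyp2}
\P_s(B_x)\ge1/b,\qquad\P_s\bigl(B_x\setminus(R_x\cup D_x)\bigr)\le e^{-b}.
\end{equation}
Let $u(x)=\P_s(R_x\mid B_x)$. Put $v=\min\{2u,1\}$ outside $W$ and $v=0$ on $W$. We check the hypotheses of Lemma \ref{lem:level}.

If $x\in U$, then $u(x)<1/2$, and \eqref{hyp2} gives $\P_s(D_x)\ge1/(2b)-e^{-b}\ge1/(4b)$. The second bound in \eqref{twosums} gives $\sum_x\P_s(D_x)\le4nL$. Therefore
\begin{equation}\label{U}
|U|/d\le16\,bLn/d\le16\,b^{1+q+2q/a}.
\end{equation}

If opening an edge $e$ destroys $D_x$, it brings an attached cluster to size at least $n$, and so increases $N$. Thus $\P_s(\omega\in D_x,\ \omega\cup\{e\}\notin D_x)\le\pi(e)$. If $x,y\notin W$ are neighbours and $R_y\cap D_x$ occurs, then opening $xy$ destroys $D_x$. Thus $\P_s(R_y\cap D_x)\le\pi(xy)$. We apply Lemma \ref{lem:compare} to the pair $x,y$ in both orders, with $\theta=1/b$, $J=b^2$ and the explorations of Lemma \ref{lem:cheap}. This gives
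\[
|v(x)-v(y)|\le2b^3\pi(xy)+4b^5\bigl(\gamma(Q_x)+\gamma(Q_y)\bigr)+4b^3e^{-b}.
\]
Accordingly, take $g=4b^5\gamma$ and $\eta=4b^3e^{-b}$. By \eqref{U}, $\eta(1+|U|/d)\le1/80$ for large $b$. Take $\ell=2b^3\pi$ off $\partial W$, and $\ell(zy)=2b\,\P_s(|\cC_y^W|\ge n)\ge v(y)$ on $\partial W$. Then
\[
\|\ell\|\le8b^4L+4bL,\qquad\sum_Qg(Q)\le672\,b^6m^3L .
\]
Lemma \ref{lem:level} now shows that
\[
\cut(W)\le10^6\,b^6m^{4+1/a}L\le10^6\,b^{66/a}L<b^{2q}
\]
for large $b$, as required.\qed

\subsection{Sprinkling}

Two more estimates allow us to iterate Proposition \ref{prop:step}. The first turns its conclusion into growth.

\begin{lemma}\label{lem:grow}
Suppose that $\Psi_t(W,n)\ge L$ for all finite $W$ with $\cut(W)\ge r$. Then, for finite $A$ and $\delta>0$,
\[
\P\bigl(\cut(\cC_A(t))\ge r,\ |\cC_A(t+\delta)|\le nL\delta/2\bigr)\le e^{-L\delta/2}.
\]
\end{lemma}

\begin{proof}
For $s\ge t$ let $f(s)=\E[e^{-|\cC_A(s)|/n};\,\cut(\cC_A(t))\ge r]$. Condition on $\cC_A(t)$ and on $\cC_A(s)=W$, with $W$ finite. The clocks of $\partial W$ ring after time $s$ at rate $1/d$ each, and the clocks of edges disjoint from $W$ are unconditioned. If $zy$ is the first edge of $\partial W$ to ring, the cluster gains at least $|\cC_y^W(s)|$ vertices. By Fatou's lemma and the monotonicity of $\Psi$,
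\[
\liminf_{h\downarrow0}\frac{f(s)-f(s+h)}h\ge Lf(s).
\]
Since $f$ is nonincreasing, it follows that $f(t+\delta)\le e^{-L\delta}$. Markov's inequality completes the proof.
\end{proof}

The second estimate recovers \eqref{hyp}. It is a form of an argument of Hutchcroft \cite{hutchcroft}, as developed in \cite[Section 2]{DERST}. It does not use \eqref{iso}, and holds on finite graphs too.

\begin{lemma}\label{lem:gap}
Let $0<t<s$ and $Z\subset V$. Let $\mathcal A$ be a family of finite sets of vertices, and $\mathcal T$ a measurable family of sets of vertices. The event $\mathcal E=\{\cC_x(s)\in\mathcal A,\ \cC_x(s)\cap Z=\emptyset,\ \cC_Z(t)\in\mathcal T\}$ satisfies
\begin{equation}\label{gap1}
\P(\mathcal E)\le\Bigl(\sum_{A\in\mathcal A}\P_s(\cC_x=A)\,\P_t(\cC_Z\in\mathcal T,\ \cC_Z\cap A=\emptyset)\Bigr)^{1-t/s}.
\end{equation}
Consequently, for every $n>0$,
\begin{equation}\label{gap2}
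\P_s(\cC_x\in\mathcal A,\ |\cC_x|\le n)\le e\,\Bigl(\sup_{A\in\mathcal A}\E_te^{-|\cC_A|/n}\Bigr)^{1-t/s}.
\end{equation}
\end{lemma}

\begin{proof}
Let $T=\cC_Z(t)$. On $\mathcal E$, let $X$ be the number of edges between $\cC_x(s)$ and $T$, divided by $d$.

First condition on $T$ and on the clocks of the edges disjoint from $T$. This determines $\cC_x^T(s)$. On $\mathcal E$ this set equals $\cC_x(s)$, and its edges to $T$, which are known to be closed at time $t$, are still closed at time $s$. Hence $\E[e^{(s-t)X};\mathcal E]\le1$.

Next condition on $\cC_x(s)=A$, where $A\cap Z=\emptyset$. Then $T$ is distributed as the cluster of $Z$ at time $t$ in the graph with $A$ deleted, and $e^{-tX}$ is the $\P_t$-probability that all edges from this set to $A$ are closed. So $\E[e^{-tX};\mathcal E]$ equals the sum in \eqref{gap1}. H\"older's inequality with exponents $s/t$ and $s/(s-t)$ proves \eqref{gap1}.

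For \eqref{gap2}, let $\mathcal T$ contain all sets, and put each vertex in $Z$ independently with probability $1-e^{-1/n}$. Then average \eqref{gap1} over $Z$, using Jensen's inequality.
\end{proof}

\section{Existence of percolation}\label{sec:existence}

\subsection{The case of small $\kappa$}\label{sec:sub}

As in the subcritical part of \cite{MVX}, we bound the size of a cluster by means of the envelope, and compare it with the number of exits.

\begin{proposition}\label{prop:lower}
Let $G$ be transitive of degree $d$, and let $k=\lceil23\sqrt\kappa\,\rceil$. If $d\ge120\kappa k$, then $dp_c\ge1+1/k$.
\end{proposition}

\begin{proof}
Let $p=(1+1/k)/d$, and let $A$ attain the minimum in \eqref{kappa}. We use the criterion of \cite{DCT}: on a transitive graph, $p\le p_c$ as soon as
\[
\varphi(x)=p\sum_{zy\in\partial A}\P(x\text{ is joined to }z\text{ by an open path in }A)<1
\]
for some $x\in A$. Here $z$ is the endpoint in $A$.

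Let $\alpha_j$ be the probability that an open self-avoiding path of length $j$ starts at a given vertex. Decomposing according to the first edge and using Harris' inequality, we get $\alpha_{j+1}\le1-(1-p\alpha_j)^d$. For $w\in[0,1]$ and $\Sigma=\sum_{i<d}(1-w)^i$, Chebyshev's sum inequality gives
\[
d-\Sigma=w\sum_{i<d}(d-1-i)(1-w)^i\ge w(d-1)\Sigma/2 .
\]
Hence $1-(1-w)^d=w\Sigma\le dw/(1+dw/4)$. It follows that
\[
\frac1{\alpha_{j+1}}\ge\frac1{(1+1/k)\alpha_j}+\frac14,\qquad\text{and so}\qquad\alpha_k\le\frac{4e}k\le\frac{11}k .
\]

The expected number of open self-avoiding paths of length less than $2k$ from $z$ is at most $2ke^2\le15k$. By the BK inequality, $x$ and $z$ are joined by a longer one with probability at most $\alpha_k^2$. Since $p|\partial A|\le2\kappa$ and $|A|\ge d/2$,
\[
\frac1{|A|}\sum_{x\in A}\varphi(x)\le2\kappa\Bigl(\frac{30k}d+\frac{121}{k^2}\Bigr)\le\frac12+\frac{242}{529}<1.\qedhere
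\]
\end{proof}

\subsection{The case of large $\kappa$}\label{sec:sup}

We return to an infinite graph with degrees in $[d,2d]$ that satisfies \eqref{iso}. The renormalization gives the following estimate.

\begin{proposition}\label{prop:perc}
Let $b_0$ be an integer, large enough in terms of $a$, and suppose that $K\ge4b_0^{2q+1}$. Then for every finite set $A$,
\[
\P_{1+22/b_0}(|\cC_A|<\infty)\le e^{-4|A|/b_0}+2e^{-b_0}.
\]
\end{proposition}

We first draw its consequences.

\begin{proof}[Proof of Theorem \ref{thm:iso}]
Since $2q+1\le141/a$, we may take $b_0=\lfloor(K/4)^{a/141}\rfloor$. For $|A|=1$ and large $K$ the bound is less than $1$. Hence $dp_c\le1+22/b_0\le1+K^{-a/150}$.
\end{proof}

\begin{corollary}\label{cor:finite}
Given $a$, $t>1$ and $\eta>0$, there are $k_0$ and $K_1$ such that, if $K\ge K_1$, then $\P_s(k_0\le|\cC_x|<\infty)\le\eta$ for all $x$ and all $s\ge t$.
\end{corollary}

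\begin{proof}
Take $b_0$ large, with $1+22/b_0\le(1+t)/2$, and put $k_0=b_0^2$ and $K_1=4b_0^{2q+1}$. Apply \eqref{gap2} between the times $1+22/b_0$ and $s$ to the family of finite sets of size at least $k_0$, and let $n\to\infty$. The resulting bound $e(3e^{-b_0})^{(t-1)/(2t)}$ is less than $\eta$ for large $b_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:perc}]
Define the scales
\[
b_k=2^kb_0,\qquad r_k=b_k^{2q},\qquad n_k=\frac d{b_0}\,2^{2qk/a},\qquad t_k=1+\frac{16}{b_0}+\sum_{j<k}\frac3{b_j}.
\]
Then $t_k\le1+22/b_0\le2$. A set of size $\lceil d/2\rceil$ in \eqref{iso} shows that $K\le2d$. By \eqref{small} and \eqref{iso},
\begin{equation}\label{sizecut}
|S|\ge n_k\quad\Longrightarrow\quad\cut(S)\ge\min\bigl\{n_k/2,\ K(2n_k/d)^a\bigr\}\ge r_k .
\end{equation}
We prove by induction on $k\ge0$ that, for every finite $A$,
\begin{equation}\label{induct}
\P\bigl(\cut(\cC_A(t_k))\ge r_k,\ |\cC_A(t_{k+1})|<n_{k+1}\bigr)\le\exp(-r_k^{1/3}).
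\end{equation}
Assume this for all indices smaller than $k$, and note that $\sum_{i\ge j}\exp(-r_i^{1/3})\le2\exp(-r_j^{1/3})$. Lemma \ref{lem:env} with $\epsilon=4/b_0$ takes the cluster to size $n_0$ by time $t_0$. Using \eqref{sizecut} and \eqref{induct} alternately from there, we obtain
\begin{equation}\label{chain1}
\P_{t_k}(|\cC_A|<n_k)\le e^{-4|A|/b_0}+2\exp(-r_0^{1/3}).
\end{equation}
Starting the same chain at an index $j<k$, we obtain
\begin{equation}\label{chain2}
\P_{t_k}(|\cC_A|<n_k)\le2\exp(-r_j^{1/3})\qquad\text{if }\cut(A)\ge r_j .
\end{equation}

We now check \eqref{hyp} with $b=b_k$, $m=b^{12}$, $n=n_k/b^3$ and $t=t_k+1/b$. By \eqref{chain1}, $\P_{t_k}(|\cC_x|\ge n_k)\ge1/b_0\ge1/b$. Together with \eqref{sizecut} and $r_k>m$, this gives the first condition.

For the second, let $A$ be finite with $\cut(A)\ge m$. If $m<r_0$, we use $|A|\ge m/2$ in \eqref{chain1} to get
\[
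\P_{t_k}(|\cC_A|<n_k)\le e^{-b^{11}}+2e^{-b^4}.
\]
If $m\ge r_0$, let $j$ be the largest index with $r_j\le m$. Then $j<k$ and $r_j>2^{-2q}m$, so \eqref{chain2} gives the bound $2\exp(-2^{-2q/3}b^4)$. Both bounds are at most $e^{-b^3}$ when $b_0$ is large. Hence $\E_{t_k}e^{-|\cC_A|/n}\le2e^{-b^3}$. For $s\in[t,t+1/b]$ we have $1-t_k/s\ge1/(2b)$, and \eqref{gap2} yields
\[
\P_s\bigl(\cut(\cC_x)\ge m,\ |\cC_x|<n\bigr)\le e\,(2e^{-b^3})^{1/(2b)}\le e^{-b}.
\]

Since $n\le db^{2q/a}$, Proposition \ref{prop:step} applies. Thus $\Psi_{t_k+2/b}(W,n)\ge b^q$ for all finite $W$ with $\cut(W)\ge r_k$. Apply Lemma \ref{lem:grow} at time $t_k+2/b$ with $L=b^q$ and $\delta=1/b$. For large $b_0$,
\[
nL\delta/2=n_kb^{q-4}/2\ge n_{k+1},\qquad L\delta/2\ge r_k^{1/3}.
\]
This proves \eqref{induct}. So \eqref{chain1} holds for every $k$, and the proposition follows on letting $k\to\infty$.
\end{proof}

\subsection{Transitive graphs}\label{sec:trans}

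We use three known facts about a transitive graph.
\begin{itemize}
\item If its growth is polynomial, then $\Gr(r)$ is comparable to an integer power of $r$ (Trofimov \cite{trofimov}).
\item If $\Gr(R)\ge R^{3/2}\Gr(1)$, then $\Gr(r)\ge cr^2\Gr(1)$ for all integers $1\le r\le R^{1/2}$, with $c>0$ universal (Tessera and Tointon \cite[Proposition 6.4]{TT}, with exponent $3/2$).
\item If $A$ is finite and nonempty and $\Gr(r)\ge2|A|$, then $|\partial A|\ge|A|/(2r)$ (the Coulhon--Saloff-Coste inequality, in the form of \cite[Lemma 7.2]{LMS}).
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The growth is superlinear, so by the first fact the second applies with arbitrarily large $R$. Thus $\Gr(r)\ge cdr^2$ for all $r$. The third fact then gives a universal $c_0>0$ such that
\[
\|\partial A\|\ge c_0(2|A|/d)^{1/2}\qquad\text{for }d/2\le|A|<\infty .
\]
In particular $\kappa\ge c_0$. Taking the geometric mean with the bound $\|\partial A\|\ge\kappa$, we obtain \eqref{iso} with $a=1/4$ and $K=(c_0\kappa)^{1/2}$. If $K\ge K_0$, Theorem \ref{thm:iso} gives $dp_c-1\le(c_0\kappa)^{-1/1200}$. Otherwise $\kappa$ is bounded by a universal constant, and the upper bound follows from the inequality $dp_c\le C$ of \cite{HST}.

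If Proposition \ref{prop:lower} applies, then $dp_c-1\ge c\kappa^{-1/2}$, which suffices because $\kappa\ge c_0$. Otherwise $d\le C\kappa^{3/2}$, and $p_c\ge1/(d-1)$ gives $dp_c-1\ge1/d\ge c\kappa^{-3/2}$.
\end{proof}

The next lemma adapts the classical argument on atoms of Watkins \cite{watkins} and Mader \cite{mader}.

\begin{lemma}\label{lem:block}
Let $G$ be transitive with $\kappa<d/16$. Then $V$ has a partition into finite blocks of size at least $d/2$, invariant under all automorphisms, such that each vertex has at most $2\kappa$ neighbours outside its block.
\end{lemma}

\begin{proof}
Let $A$ be a minimizer in \eqref{kappa} of least cardinality. Suppose that an image $A'\ne A$ of $A$ under an automorphism meets $A$. Counting edges gives
\[
\|\partial(A\cap A')\|+\|\partial(A\cup A')\|\le2\kappa,\qquad
\|\partial(A\setminus A')\|+\|\partial(A'\setminus A)\|\le2\kappa .
\]
If $|A\cap A'|\ge d/2$, the first inequality makes $A\cap A'$ a smaller minimizer. If $|A\setminus A'|=|A'\setminus A|\ge d/2$, the second does the same for $A\setminus A'$. So both sets have fewer than $d/2$ vertices, and by \eqref{small} each has at most $4\kappa$. Then $|A|\le8\kappa<d/2$, a contradiction.

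The images of $A$ therefore partition $V$. By transitivity, every vertex has the same number $|\partial A|/|A|\le2\kappa$ of neighbours outside its block.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In each case we estimate $\kappa$ and apply Theorem \ref{thm:main}.

(i) Suppose that $\kappa(G_r)<d_r/16$, and choose neighbours $x,y$ in $G$ that lie in different blocks of $G_r$. A vertex within $G$-distance $r-1$ of $x$ is a $G_r$-neighbour of $x$ outside the block of $x$, or a $G_r$-neighbour of $y$ outside the block of $y$. So $\Gr(r-1)\le4\kappa(G_r)$. Since $d_r\ge\Gr(r-1)$, in all cases $\kappa(G_r)\ge\Gr(r-1)/16$.

(ii) If $\kappa<d/16$, there are edges inside blocks and edges between blocks, and no automorphism maps one kind to the other. So edge-transitivity forces $\kappa\ge d/16$.

(iii) In a Cayley graph, the block $A$ of the identity satisfies $hA=A$ for all $h\in A$, and so is a finite subgroup. If finite subgroups have bounded order, then $\kappa\ge d/16$ for large $d$. Conversely, fix a finite symmetric generating set $S_0$ not containing the identity, and let $H$ be a finite subgroup with $|H|\ge|S_0|$. For the generating set $S_0\cup(H\setminus\{1\})$, the choice $A=H$ shows that $\kappa\le2|S_0|$, while $d\ge|H|-1$.
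\end{proof}

\subsection{The density of the infinite or giant cluster}\label{sec:finite}

\begin{proof}[Proof of Theorem \ref{thm:giant}]
As before $K\le2d$, so $d\to\infty$. The parameter $p=\lambda/d$ corresponds to a time $s\ge\lambda$ with $s\to\lambda$. For infinite graphs the result follows from \eqref{local} and Corollary \ref{cor:finite}.

Let the graphs be finite, and put $M=(|V|/d)^{1/2}\ge1$. Fix a large integer $\rho$, and go far enough along the sequence that $d,K\ge4\rho^3$. Let $Z\subset V$ and an integer $j\le\rho^3$ satisfy $j|Z|\ge\rho dM$. Form an infinite graph $G^{Z,j}$ by giving each vertex of $Z$ an additional $j$ edges, each leading to the root of its own $(d-1)$-ary tree. Its degrees lie in $[d,2d]$.

We claim that $G^{Z,j}$ satisfies \eqref{iso} with exponent $a/2$ and constant $\rho/4$. Write a finite set of at least $d/2$ vertices as $A'=A\cup F$, with $A\subset V$ and $F$ inside the trees. Then
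\[
\|\partial A'\|\ge\|\partial_GA\|+j|A\cap Z|/d+|F|/2 .
\]
If $|F|\ge|A'|/2$, the last term suffices. If $|A'|/2<|A|\le|V|/2$, the first term suffices, by \eqref{small} and \eqref{iso}. In the remaining case $|A|>|V|/2$ and $|A'|\le2|V|$, and we need the lower bound $\rho M^a/2$. The second term provides it if $|A\cap Z|\ge|Z|/2$. Otherwise $|V\setminus A|\ge dM/(2\rho^2)$, and the first term is at least $\min\{dM/(4\rho^2),K(M/\rho^2)^a\}\ge\rho M^a$. This proves the claim.

Fix $t\in(1,\lambda)$ and $\eta\in(0,1)$. Take $k_0$ and $K_1$ from Corollary \ref{cor:finite} for the exponent $a/2$. Choose $\rho\ge\max\{4K_1,2\lambda/\eta\}$, and put $k_1=dM/\rho^2$. We use the corollary twice.

First let $j=\rho$, and let $Z$ be a uniformly chosen set of size $\lceil dM\rceil$. A cluster of $G$ with no open additional edge is a finite cluster of $G^{Z,j}$. So in $G$,
\[
\P_s(k_0\le|\cC_x|<k_1)\le\eta+k_1\cdot\frac{2dM}{|V|}\cdot\frac{\rho\lambda}d\le2\eta .
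\]
Next let $j=\rho^3$ and $Z=A$, for any $A\subset V$ with $|A|\ge k_1$. This gives $\P_t(|\cC_y|\ge k_0,\ \cC_y\cap A=\emptyset)\le\eta$ in $G$. By \eqref{gap1}, applied in $G$ to the set $\{y\}$,
\[
\P\bigl(|\cC_x(s)|\ge k_1,\ y\notin\cC_x(s),\ |\cC_y(t)|\ge k_0\bigr)\le\eta^{1-t/\lambda}.
\]
Harris' inequality and \eqref{local} now give, uniformly in $x$ and $y$,
\[
\P_s(y\in\cC_x)\ge\zeta(\lambda)\zeta(t)-2\eta-\eta^{1-t/\lambda}-o(1).
\]
Letting $\eta\to0$ and then $t\uparrow\lambda$, we conclude that
\begin{equation}\label{twopoint}
\min_{x,y}\P_s(y\in\cC_x)\ge\zeta(\lambda)^2-o(1).
\end{equation}

For fixed $k$, let $Y_k$ be the fraction of vertices in clusters of size at least $k$. Given $\cC_x=S$ with $|S|<k$ and $y\notin S$, the probability that $|\cC_y|<k$ exceeds its unconditional value by at most the probability of an open path of length at most $k$ from $y$ to $S$. These errors sum over $y$ to at most $k\sum_{i\le k}\lambda^i$. So $Y_k$ has variance $O(1/|V|)$, and $Y_k\to\zeta_k(\lambda)$ in probability.

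Let $L_1\ge L_2$ be the densities of the two largest clusters. Then
\[
L_1+L_2\le Y_k+\frac{2k}{|V|},\qquad\frac1{|V|^2}\sum_x|\cC_x|\le L_1Y_k+\frac k{|V|}.
\]
As $k$ is arbitrary, the first inequality gives $L_1+L_2\le\zeta(\lambda)+o(1)$ in probability. The second, with \eqref{twopoint}, gives $\E L_1\ge\zeta(\lambda)-o(1)$. Hence $L_1\to\zeta(\lambda)$ and $L_2\to0$ in probability.
\end{proof}

\appendix
\section{Estimates on cuts}

\begin{proof}[Proof of Lemma \ref{lem:cells}]
We use the standard uncrossing of cuts. Let $\Lambda\subset V$ be finite. Among its partitions into cells with $\|\partial Q\|\le m$, choose one with the fewest edges between different cells. Such partitions exist, since singletons qualify. Write $e(X,Y)$ for the number of edges between $X$ and $Y$. For $S\subset\Lambda$, let $\alpha(S)$ be the number of edges inside $S$ that join different cells, and let
\[
\beta(S)=\sum_Qe(Q\cap S,Q\setminus S)\le|\partial S|.
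\]
We show by induction on $|S|$ that $\|\partial S\|\le m$ implies $\alpha(S)\le\beta(S)$.

Suppose first that $e(Q\cap S,Q\setminus S)\le e(Q\cap S,S\setminus Q)$ for every cell $Q$. Then $|\partial(Q\setminus S)|\le|\partial Q|$. So $S$ and the nonempty sets $Q\setminus S$ form an admissible partition. Passing to it changes the number of edges between cells by $\beta(S)-\alpha(S)$, which must therefore be nonnegative.

Otherwise some $Q$ has $e(Q\cap S,Q\setminus S)>e(Q\cap S,S\setminus Q)$. Then $|\partial(S\setminus Q)|\le|\partial S|$, and by induction
\[
\alpha(S)=\alpha(S\setminus Q)+e(Q\cap S,S\setminus Q)\le\beta(S\setminus Q)+e(Q\cap S,Q\setminus S)=\beta(S).
\]

By \eqref{sizes}, the number of cells met by a set $S\subset\Lambda$ with $\|\partial S\|\le m$ is thus at most
\[
\sum_Q\|\partial(Q\cap S)\|=\|\partial S\|+2\alpha(S)/d\le3m .
\]
Finally, let $\Lambda$ increase to $V$ along a sequence for which the relation of belonging to the same cell converges pointwise. By \eqref{sizes}, the limiting cells are finite. For large $\Lambda$, a limiting cell is contained in a cell of $\Lambda$ and has no edge to the rest of that cell. So it satisfies $\|\partial Q\|\le m$. The bound $3m$ also passes to the limit, and then to subsets of $S$.
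\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:level}]
Put
\[
\ell'(xy)=\ell(xy)+\bigl(g(Q_x)+g(Q_y)\bigr)\indic_{\{Q_x\ne Q_y\}},\qquad h(x)=2g(Q_x)+\eta .
\]
Then $\|\ell'\|\le\|\ell\|+m\sum_Qg(Q)$, and $|v(x)-v(y)|\le\ell'(xy)+h(x)$ for all neighbours $x,y$. Let $\ell'(x)=d^{-1}\sum_{y\sim x}\ell'(xy)$, and call $x\in U$ \emph{flat} if $\ell'(x)<h(x)$. A flat vertex has fewer than $d/2$ edges with $\ell'>2h(x)$. So it has more than $d/2$ neighbours $y$ with $|v(y)-v(x)|\le3h(x)$.

Consider the edges $xy$ with $v(x)<v(y)$; for these, $x\in W\cup U$. Call such an edge \emph{exceptional} if $x$ is flat and $v(y)-v(x)\le2h(x)$, and \emph{ordinary} otherwise. An ordinary edge with $x\in W$ or $x$ flat has $v(y)-v(x)\le2\ell'(xy)$. A vertex $x\in U$ that is not flat has $d^{-1}\sum_{y\sim x}|v(y)-v(x)|\le\ell'(x)+2h(x)\le3\ell'(x)$. Therefore
\begin{equation}\label{ordinary}
\frac1d\sum_{xy\text{ ordinary}}\bigl(v(y)-v(x)\bigr)\le8\|\ell'\|.
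\end{equation}

Say that $xy$ \emph{crosses} the level $\tau$ if $v(x)<\tau\le v(y)$. If an exceptional edge $xy$ crosses $\tau$, then
\begin{equation}\label{crowd}
\text{more than $d/2$ neighbours $z$ of $x$ satisfy }|v(z)-\tau|\le5h(x).
\end{equation}
Call $\tau\in(10\eta,1-10\eta)$ \emph{good} if at most $d/2$ vertices $z$ satisfy $|v(z)-\tau|\le10\eta$. All such vertices lie in $U$. So the good levels have Lebesgue measure at least $1-20\eta-40\eta|U|/d\ge1/2$.

Call a cell $Q$ that meets $U$ \emph{crowded} at $\tau$ if more than $d/2$ vertices $z$ in or adjacent to $Q$ satisfy $|v(z)-\tau|\le20g(Q)$. By \eqref{sizes}, at most $2dm^{1/a}$ vertices are in or adjacent to $Q$. So $Q$ is crowded on a set of levels of measure at most $160\,m^{1/a}g(Q)$.

Let $\tau$ be good, and let $xy$ be an exceptional edge crossing it. By \eqref{crowd}, $h(x)>2\eta$. Hence $h(x)<4g(Q_x)$, and \eqref{crowd} shows that $Q_x$ is crowded at $\tau$. Now let $A_\tau$ be the union of $\{v<\tau\}$ and the cells crowded at $\tau$. It is finite and contains $W$. Each edge of $\partial A_\tau$ is an ordinary edge crossing $\tau$, or lies in the boundary of a crowded cell. Integrating the inequality $\cut(W)\le\|\partial A_\tau\|$ over the good levels and using \eqref{ordinary}, we get
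\[
\tfrac12\cut(W)\le8\|\ell'\|+160\,m^{1+1/a}\sum_Qg(Q)\le8\|\ell\|+168\,m^{1+1/a}\sum_Qg(Q).\qedhere
\]
\end{proof}

\end{document}
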